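\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^{N-1}}
\newcommand{\tc}{{\rm tc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\col}{\mathcal C}
\newcommand{\fam}{\mathcal M}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Uniqueness for the Plateau problem among surfaces of every topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma\subset\R^N$ be a smooth Jordan curve of total curvature less than $4\pi$, symmetric about a point or a line which it does not meet. We prove that $\Gamma$ bounds exactly one minimal surface, and that this is an embedded disc. Nothing is assumed on the genus, orientability or stability of the competitors, and the constant $4\pi$ is optimal. This confirms a conjecture of Ekholm, White and Wienholtz for such curves. Without symmetry, we reach the same conclusion when the total curvature is less than $(3+1/N)\pi$. As an application we obtain a uniqueness theorem for the Plateau problem with partial free boundary on a plane.
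\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification:} 53A10, 49Q05, 31B05.

\section{Introduction}\label{sec:intro}

Let $\Gamma\subset\R^N$, $N\ge3$, be a smooth Jordan curve and let $\tc(\Gamma)$ be its total curvature. The Douglas--Rad\'o solution of the Plateau problem is a minimal disc spanning $\Gamma$. We ask when this disc is the \emph{only} minimal surface spanning $\Gamma$, allowing competitors which have any genus and which may be non-orientable or unstable.

The example to keep in mind is the boundary of a tall piece of Scherk's graph over a square. It consists of four long vertical segments, joined in pairs at the top and at the bottom. It is invariant under the half-turn about the vertical axis, and its total curvature is close to $4\pi$. After a small symmetric perturbation it bounds two minimal discs (Section \ref{sec:examples}). Our main result says that, for curves with this kind of symmetry, a second solution never occurs below $4\pi$.

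\begin{theorem}\label{teo:main}
Let $\Gamma\subset\R^N$ be a smooth Jordan curve with $\tc(\Gamma)<4\pi$. Suppose that $\Gamma$ is invariant under the reflection through a point, or through a line, disjoint from $\Gamma$. Then exactly one minimal surface spans $\Gamma$, and it is an embedded disc.
\end{theorem}

For $N=3$ the hypothesis means precisely that some isometric involution of $\R^3$ acts on $\Gamma$ without fixed points. The constant $4\pi$ cannot be increased, and for $N\ge4$ the line cannot be replaced by a plane; see Section \ref{sec:examples}. For arbitrary curves the same method gives the following.

\begin{theorem}\label{teo:general}
Let $\Gamma\subset\R^N$ be a smooth Jordan curve with $\tc(\Gamma)<(3+\frac1N)\pi$. Then exactly one minimal surface spans $\Gamma$, and it is an embedded disc.
\end{theorem}

Let us place these statements among the known ones. Nitsche \cite{Ni} proved that an analytic curve in $\R^3$ with $\tc(\Gamma)\le4\pi$ bounds only one minimal \emph{disc}; see \cite{LJ,ALLS} for extensions. His argument rests on the Gauss--Bonnet formula, and gives no information on other topological types. These were excluded in \cite{Me,MY} when, in addition, $\Gamma$ lies on the boundary of a convex body of $\R^3$. Ekholm, White and Wienholtz \cite{EWW} showed that every minimal surface in $\R^N$ spanning a curve with $\tc(\Gamma)\le4\pi$ is embedded. They also found curves in $\R^3$ with $\tc(\Gamma)<4\pi$ which bound minimal M\"obius strips, so that Theorem \ref{teo:main} is false if the symmetry is simply dropped. They conjectured \cite[Section 5]{EWW} that a smooth curve with $\tc(\Gamma)\le4\pi$ bounds one minimal disc, at most two minimal M\"obius strips, and nothing else. The orientable case of this problem is raised again in \cite{WhL,Wh}. Using mean curvature flow, White \cite{Wh} proved that a minimal surface in $\R^3$ is a disc if $\tc(\Gamma)\le3\pi$, and also if it is orientable and $\tc(\Gamma)\le(2\pi)^{3/2}e^{-1/2}\approx3.04\,\pi$.

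Theorem \ref{teo:main} reaches the conjectured threshold with no convexity assumption and in every codimension. Theorem \ref{teo:general} raises White's two constants to $10\pi/3$ and extends his $3\pi$ theorem to $\R^N$. We stress what is \emph{not} proved here: we do not exclude orientable surfaces of positive genus for general curves with $(3+\frac1N)\pi\le\tc(\Gamma)\le4\pi$, and we do not treat symmetric curves with $\tc(\Gamma)=4\pi$.

Our interest in the question comes from the work of Bellettini, Marziani and Scala \cite{BMS} on the Plateau problem with partial free boundary on a plane. For one or two Cartesian arcs over the boundary of a convex domain, they identify the non-parametric minimizers with halves of least-area discs or annuli. It is natural to ask when such a problem has no other solution at all, and whether convexity and the Cartesian structure are needed for this. Theorem \ref{teo:free} gives an answer for one symmetric arc.

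The idea of the proof is as follows. A handle, a cross-cap, or a second solution always produces two arcs whose endpoints alternate on $\Gamma$, and such that one lies strictly above the other in some direction $v$. Let $U_1(v)$ be the largest possible difference in height, and let $U_2(v)$ be the analogous quantity for two independent pairs of arcs. We show that $U_1$ and $U_2$ are subharmonic functions of $v$, while the total curvature bounds the size of the sets where $U_1$ and $U_2-U_1$ are positive. The symmetry forces $U_1=U_2-U_1$ on an equator of the sphere of directions. We can therefore glue these two functions along the equator, and the Faber--Krahn inequality implies that they vanish.

Some ingredients are classical. Counting critical points of height functions goes back to Rad\'o. The linear equation satisfied by the support function of a minimal surface is well known, and the Faber--Krahn inequality on the sphere of directions is the basis of the stability theorem of Barbosa and do Carmo \cite{BdC}. Our minimax heights are related to those of extended persistent homology \cite{CEH}. Tkachev \cite{Tk} recently obtained a different subsolution property, also independent of the topology, for convex hulls of plane sections. Unlike Schoen \cite{Sc}, we do not use the symmetry through moving planes.

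The paper is organized as follows. Section \ref{sec:prelim} contains the notation and the definition of the gap functions $U_1$ and $U_2$. In Section \ref{sec:sub} we prove that they are subharmonic, and in Section \ref{sec:rigidity} we show that $U_1\equiv0$ leaves room only for one disc. Theorems \ref{teo:main} and \ref{teo:general} are proved in Section \ref{sec:uniqueness}. The free boundary problem is discussed in Section \ref{sec:free}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Minimal surfaces and height functions}

Throughout, smooth means $C^\infty$. A \emph{minimal surface spanning $\Gamma$} is a continuous map from a compact connected surface to $\R^N$ which is conformal and harmonic in the interior and maps the boundary homeomorphically onto $\Gamma$. We use the following result \cite[Theorem 3.2]{EWW}.

\begin{theorem}[\textbf{Ekholm, White and Wienholtz}]\label{teo:EWW}
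If $\Gamma\subset\R^N$ is a smooth Jordan curve with $\tc(\Gamma)\le4\pi$, then every minimal surface spanning $\Gamma$ is a smooth embedded manifold with boundary.
\end{theorem}

From now on we assume $\tc(\Gamma)<4\pi$, and we identify a minimal surface $M$ with its image. Its interior is real analytic.

For $v\in\R^N$ we set $h_v(x):=v\cdot x$; this function is harmonic on $M$. For a.e. $v$ the restriction $h_v|_\Gamma$ is a Morse function, and we let $k(v)\ge1$ be the number of its local maxima. If $\mu$ is the uniform probability measure on $\Sph$, then \cite[Theorem 3.1]{Mi}
\begin{equation}\label{eq:milnor}
\tc(\Gamma)=2\pi\int_{\Sph}k\,d\mu .
\end{equation}

\begin{lemma}[\textbf{Critical values are harmonic}]\label{lem:harmonic}
Let $M$ be a minimal surface spanning $\Gamma$.
\begin{enumerate}[label=$(\alph*)$]
\item If $x_0$ is an interior nondegenerate critical point of $h_{v_0}|_M$, then for $v$ near $v_0$ the function $h_v|_M$ has a unique critical point $x(v)$ near $x_0$. The function $\lambda(v):=h_v(x(v))$ is harmonic, and $\nabla\lambda(v)=x(v)$.
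\item Let $M'\subset M\setminus\Gamma$ be compact, and let $E$ be the set of $v$ such that $h_v|_M$ has a degenerate critical point in $M'$. Then $E=-E$ is closed and $\mathcal H^{N-1}(E)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point $x$ is critical when the tangential part $v^\top$ of $v$ vanishes at $x$. The Hessian is then the shape operator $A_v$, which is symmetric and trace-free on the plane $T_xM$. Hence either $A_v=0$, or $A_v$ is invertible and $A_v^{-1}$ is trace-free.

$(a)$ The implicit function theorem gives a smooth $x(v)$, and $\nabla\lambda(v)=x(v)$ because $x(v)$ is critical. Differentiating $v^\top=0$ we find $D^2\lambda(v)\,w=-A_v^{-1}w^\top$ for all $w\in\R^N$. Thus $\Delta\lambda=-{\rm tr}\,A_v^{-1}=0$.

$(b)$ Closedness follows from the compactness of $M'$. The normal bundle of $M\setminus\Gamma$ has dimension $N$, and on it the map $(x,v)\mapsto v$ has rank $N-2+{\rm rank}\,A_v$. So $E$ is contained in the image of the set where this smooth map has rank $N-2$. By \cite[3.4.3]{Fe}, this image has Hausdorff dimension at most $N-2$.
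\end{proof}

We say that $v$ is \emph{regular} for $M$ if $h_v|_\Gamma$ is a Morse function and all critical points of $h_v|_M$ are interior and nondegenerate. By Sard's theorem the regular vectors form an open set of full measure. We denote by ${\rm Crit}(M,v)$ the union of the critical sets of $h_v|_M$ and $h_v|_\Gamma$.

\begin{remark}\label{rem:gradient}
Let $f$ be a Lipschitz function on an open subset of $\R^N$, with $f(v)\in h_v({\rm Crit}(M,v))$ for a.e. $v$. Then $\nabla f(v)\in{\rm Crit}(M,v)$ for a.e. $v$. Indeed, near a regular vector ${\rm Crit}(M,v)$ consists of finitely many smoothly varying points $x_j(v)$, and the gradient of $v\mapsto h_v(x_j(v))$ is $x_j(v)$. Moreover, two Lipschitz functions have the same gradient a.e. on the set where they agree.
\end{remark}

\subsection{Subharmonic functions}

For Lipschitz functions $f,g$ on $\Sph$ we set
\[
Q(f,g):=\int_{\Sph}\big(\nabla f\cdot\nabla g-(N-1)fg\big)\,d\mu,\qquad Q(f):=Q(f,f).
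\]
We need the following standard facts.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Let $U$ be Lipschitz on an open subset of $\R^N$, and let $E$ be closed with $\mathcal H^{N-1}(E)=0$. Suppose that near every $v_0\notin E$ there is a harmonic function $\lambda\le U$ with $\lambda(v_0)=U(v_0)$. Then $U$ is subharmonic.
\item\label{S2} If $U$ is Lipschitz, positively $1$-homogeneous and subharmonic on $\R^N$, then $Q(U,g)\le0$ for every Lipschitz $g\ge0$.
\item\label{S3} If $\psi\not\equiv0$ is Lipschitz and $\mu(\{\psi\ne0\})<\frac12$, then $Q(\psi)>0$.
\item\label{S4} If $f$ is Lipschitz and even, then $\int|\nabla f|^2d\mu\ge2N\big(\int f^2d\mu-(\int f\,d\mu)^2\big)$.
\end{enumerate}

In \ref{S1} the local sub-mean-value inequality holds outside $E$, and $E$ is removed by cut-off functions whose gradients tend to zero in $L^1_{\rm loc}$. Property \ref{S2} is the expression of the Laplacian in polar coordinates. Property \ref{S3} is the spherical Faber--Krahn inequality \cite{FH}, since the first Dirichlet eigenvalue of a hemisphere is $N-1$. Finally \ref{S4} holds because $2N$ is the eigenvalue of the spherical harmonics of degree two.

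\subsection{Setting of the problem: arcs and gaps}

We fix a finite nonempty family $\fam$ of minimal surfaces spanning $\Gamma$. All chains have coefficients in $\Z_2$.

For $\eps>0$ we choose in each $M\in\fam$ a closed collar $\col$ of $\Gamma$, with a retraction $\Pi\colon\col\to\Gamma$ such that every $x\in\col$ is joined to $\Pi(x)$ by a path in $\col$ of length at most $\eps$. After a small perturbation, the inner boundary curve of $\col$ is real analytic. For $\eps=0$ we set $\col:=\Gamma$. An \emph{$\eps$-arc} is a continuous path, not necessarily injective, in one of the surfaces $M\in\fam$, with both endpoints in the collar of $M$. A $0$-arc is simply called an \emph{arc}.

We order the points of $\Gamma$ by a parametrization on $[0,1)$. For $p,q\in\Gamma$ let $[p,q]\in\Z_2$ be $1$ if $p<q$ and $0$ otherwise, and extend this bilinearly to $0$-chains. For two $\eps$-arcs, possibly in different surfaces, we put
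\[
\pair\alpha\beta:=[\Pi(\partial\alpha),\Pi(\partial\beta)]\in\Z_2 .
\]
For arcs, the following properties are immediate.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} If $\alpha$ and $\beta$ have no common endpoint, then $\pair\alpha\beta=\pair\beta\alpha$. This number is $1$ if and only if the endpoints of $\alpha$ and $\beta$ alternate on $\Gamma$.
\item\label{L2} If $J$ is a path in $\Gamma$ which contains no endpoint of $\beta$, then $\pair J\beta=\pair\beta J=0$.
\end{enumerate}

\begin{definition}[\textbf{Gap functions}]
An $\eps$-system of order $s\in\{0,1,2\}$ is a list of $\eps$-arcs $(\alpha_i,\beta_i)_{i=1}^s$ such that the matrix $(\pair{\alpha_i}{\beta_j})$ is invertible over $\Z_2$. Its value at $v\in\R^N$ is
\[
\sum_{i=1}^s\Big(\min_{\alpha_i}h_v-\max_{\beta_i}h_v\Big);
\]
the empty system has value $0$. For $r=1,2$ we let $U_r(v)$ be the supremum of the values at $v$ of all $0$-systems of order at most $r$.
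\end{definition}

\begin{lemma}\label{lem:basic}
The functions $U_1$ and $U_2$ are Lipschitz, positively $1$-homogeneous and even, and $0\le U_1\le U_2\le2U_1$.
\end{lemma}

\begin{proof}
The values of the systems are positively $1$-homogeneous and uniformly Lipschitz in $v$, and $0\le U_1\le U_2$ by definition. An invertible $2\times2$ matrix has two nonzero entries in different rows and columns. So a system of order two splits into two systems of order one, whence $U_2\le2U_1$.

Prolonging both ends of each $\alpha_i$ slightly along $\Gamma$, in the direction of increasing parameter, does not change the matrix. Hence in the definition of $U_r$ we may assume that no $\alpha_i$ shares an endpoint with a $\beta_j$. By \ref{L1} we can then interchange the $\alpha_i$ with the $\beta_i$, which shows that $U_r(-v)=U_r(v)$.
\end{proof}

The next lemma allows us to discard paths contained in a collar. Given $\tau\ge0$, the \emph{$\tau$-value} of a system of order $s$ is its value minus $s\tau$.

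\begin{lemma}[\textbf{Exchange}]\label{lem:exchange}
Let $\tau\ge2\eps|v|$ and let $(\alpha_i,\beta_i)_{i=1}^s$ be an $\eps$-system. Suppose that $\partial\alpha_i=\sum_l\partial\alpha'_l$ for some $i$, where the $\alpha'_l$ are finitely many $\eps$-arcs in the same surface as $\alpha_i$, with $\min_{\alpha'_l}h_v\ge\min_{\alpha_i}h_v$. Then one of the following operations yields an $\eps$-system whose $\tau$-value at $v$ is not smaller:
\begin{enumerate}[label=$(\alph*)$]
\item replacing $\alpha_i$ by some $\alpha'_l$ which is not contained in the collar;
\item deleting $\alpha_i$ and some $\beta_j$.
\end{enumerate}
The analogous statement holds for $\beta_i$, with $-v$ in place of $v$.
\end{lemma}

\begin{proof}
The determinant is linear in the $i$-th row, so it remains nonzero when $\alpha_i$ is replaced by a suitable $\alpha'_l$. If $\alpha'_l$ is not contained in the collar we are in case $(a)$. Otherwise we expand the new determinant along the $i$-th row. We find $j$ such that $\pair{\alpha'_l}{\beta_j}=1$ and the complementary minor is nonzero. Applying \ref{L2} to $\Pi\circ\alpha'_l$, we get a point $x$ of $\alpha'_l$ and an endpoint $y$ of $\beta_j$ with the same projection on $\Gamma$. Hence
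\[
\min_{\alpha_i}h_v-\max_{\beta_j}h_v\le h_v(x)-h_v(y)\le2\eps|v|\le\tau ,
\]
and we are in case $(b)$. For $\beta_i$ one uses columns instead of rows.
\end{proof}

\begin{lemma}[\textbf{Gaps and total curvature}]\label{lem:count}
We have
\begin{equation}\label{eq:count}
\mu(\{U_1>0\})+\mu(\{U_2>U_1\})\le\frac{\tc(\Gamma)}{2\pi}-1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h_v|_\Gamma$ be a Morse function, and consider a $0$-system. Prolong $\alpha_i$ at both ends by paths $J_1,J_2\subset\Gamma$ which climb monotonically to local maxima of $h_v|_\Gamma$, and call the result $\alpha'$. Then $\partial\alpha_i=\partial\alpha'+\partial J_1+\partial J_2$. By Lemma \ref{lem:exchange} with $\eps=\tau=0$, we can either replace $\alpha_i$ by $\alpha'$ or lower the order, without decreasing the value. After finitely many steps all the $\alpha_i$ end at local maxima.

The chains $\partial\alpha_i$ are linearly independent. They now lie in the space of $0$-chains made of an even number of local maxima, which has dimension $k(v)-1$. So the order is at most $k(v)-1$. It follows that $U_1(v)=0$ if $k(v)=1$, and that $U_2(v)=U_1(v)$ if $k(v)\le2$. The left-hand side of \eqref{eq:count} is therefore at most $\int(k-1)\,d\mu$, and we conclude by \eqref{eq:milnor}.
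\end{proof}

\section{Subharmonicity of the gap functions}\label{sec:sub}

This section is devoted to the following result.

\begin{theorem}[\textbf{Subharmonicity}]\label{teo:sub}
The functions $U_1$ and $U_2$ are subharmonic on $\R^N$.
\end{theorem}

The best height of a path which has to cross several saddles is a minimum of harmonic functions, and has no reason to be subharmonic. The point is that, by the maximum principle, such a path splits into arcs each of which crosses only one saddle at its lowest level.

To make this precise we fix $\eps>0$ and $M\in\fam$. Let $M'$ be the closure of $M\setminus\col$, and let $E$ be as in Lemma \ref{lem:harmonic}$(b)$.

\begin{definition}
An $\eps$-arc $\alpha$ in $M$ is elementary at $v_0$ if there is a harmonic function $\lambda$ near $v_0$, with $\lambda(v_0)=\min_\alpha h_{v_0}$, having the following property. For each $v$ near $v_0$, $\alpha$ is homotopic in $M$, with fixed endpoints, to a path on which the minimum of $h_v$ equals $\lambda(v)$.
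\end{definition}

\begin{lemma}[\textbf{Decomposition into elementary arcs}]\label{lem:decomp}
Let $v_0\notin E$ and $h:=h_{v_0}$. There is a finite set $\Lambda\subset\R$ such that every $\eps$-arc $\alpha$ in $M$ is homologous in $M$ to a finite sum of $\eps$-arcs $\alpha'_l$ satisfying:
\begin{enumerate}[label=$(\arabic*)$]
\item $\min_{\alpha'_l}h\ge\min_\alpha h$;
\item either $\alpha'_l\subset\col$, or $\alpha'_l$ is elementary at $v_0$ and $\min_{\alpha'_l}h\in\Lambda$.
\end{enumerate}
\end{lemma}

Here homologous means that the difference is the boundary of a $2$-chain in $M$. In particular $\partial\alpha=\sum_l\partial\alpha'_l$.

\begin{proof}
Since $v_0\notin E$, the harmonic function $h$ is not constant on the analytic curve $\partial M'$. Hence the set $P$, formed by the critical points of $h|_M$ in $M'$ and the critical points of $h|_{\partial M'}$, is finite. We take $\Lambda:=h(P)$. We call $\min_\alpha h$ the \emph{level} of $\alpha$, and we say that $\alpha$ is \emph{good} if the conclusion holds for it.

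\step{1: Two kinds of elementary arcs.} Let $c\in P$.

(a) Suppose that $dh(c)\ne0$, so that $c\in\partial M'\subset\col$. Let $\alpha$ be an $\eps$-arc which starts at $c$ with a smooth piece along which $h$ has positive derivative, and afterwards stays in $\{h>h(c)\}$. Then $\min_\alpha h_v=v\cdot c$ for $v$ near $v_0$, so $\alpha$ is elementary.

(b) Suppose that $dh(c)=0$, and take coordinates centred at $c$ in which $h=h(c)+z_1^2-z_2^2$. Let $\alpha$ be an $\eps$-arc which crosses $c$ once, along a segment of the $z_1$-axis, and otherwise stays in $\{h>h(c)\}$. For $v$ near $v_0$, translate this segment so that it passes through the critical point $x(v)$ of Lemma \ref{lem:harmonic}, and reconnect its ends by short paths. The function $h_v$ is convex on the translated segment, so the minimum of $h_v$ on the new path is $h_v(x(v))$. By Lemma \ref{lem:harmonic}$(a)$, $\alpha$ is elementary.

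\step{2: An ascending flow.} Assume by contradiction that some $\eps$-arcs are not good, and let $t$ be the supremum of their levels. All $\eps$-arcs contained in $\{h>t\}$ or in $\col$ are good. Set $K:=M'\cap\{h=t\}$.

Let $M''\subset M\setminus\Gamma$ be a compact neighbourhood of $M'$ containing no further critical point of $h|_M$. Let $\nu$ be a unit tangent field of $M$, defined near $\partial M'$ and normal to $\partial M'$. Consider
\[
\xi:=\zeta\,\big(\nabla h-\chi\,(\nabla h\cdot\nu)\,\nu\big).
\]
Here $\chi,\zeta\colon M\to[0,1]$ are smooth, $\chi$ is supported near $\partial M'$ with $\{\chi=1\}=\partial M'$, and $\zeta$ equals $1$ on $M''$ and vanishes near $\Gamma$. The flow of $\xi$ preserves $\col$ and does not decrease $h$, and $dh(\xi)>0$ on $M''\setminus P$.

Choose $\varrho>0$ so small that, for each $z\in K$, the closed ball $\overline B(z,2\varrho)$ of $M$ lies in a coordinate disc $D_z\subset M''$ with these properties: $D_z$ is centred at a point of $K$; it contains no point of $P$ except possibly its centre; and on it $h-t$ equals $z_1$ or $z_1^2-z_2^2$. Then, for $\delta>0$ small enough:
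\begin{enumerate}[label=(\roman*)]
\item the balls $B(z,\varrho)$, $z\in K$, cover $M'\cap\{t-\delta<h\le t\}$;
\item if $y\in B(z,\varrho)$ and $t-\delta<h(y)\le t$, the forward trajectory of $y$ either enters $\{h>t\}$ or converges to a point of $P\cap K$, before leaving $B(z,2\varrho)$.
\end{enumerate}
Property (i) follows by compactness. As for (ii), a trajectory going from $B(z,\varrho)$ to $\partial B(z,2\varrho)$ covers a definite length outside a fixed small neighbourhood of $P$. Along it $h$ therefore increases by a definite amount, which exceeds $\delta$ if $\delta$ is small. A trajectory which stays forever in $B(z,2\varrho)\cap\{h\le t\}$ converges to a point of $P$, and this point is in $K$ as soon as $\Lambda\cap(t-\delta,t)=\emptyset$.

\step{3: Cutting an arc.} Let $\alpha$ be an $\eps$-arc which is not good and has level greater than $t-\delta$. By (i) we can cut $\alpha$ into finitely many pieces, each contained in $\{h>t\}$, or in $M\setminus M'$, or in a ball $B(z,\varrho)$. To every endpoint $y$ of a piece we attach a path, called a tail, which goes from $y$ to $\col$ and on which $h\ge h(y)$. It consists of two parts.

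The first part ends at a point $\widehat y$. If $h(y)\le t$ and $y$ is an endpoint of a piece of the third kind, we follow the trajectory in (ii), until it has just entered $\{h>t\}$ or up to its limit. If this limit is not in $\col$, it is a saddle, and we continue slightly into $\{h>t\}$. In all other cases we put $\widehat y:=y$.

If $\widehat y\in\col$ the second part is constant. Otherwise $h(\widehat y)>t$. By the maximum principle, the component of $M\cap\{h>t\}$ containing $\widehat y$ meets $\Gamma$, and we join $\widehat y$ to $\col$ inside this component. Notice that the tail of a point of $\col$ lies in $\col$, and the tail of a point of $\{h>t\}$ lies in $\{h>t\}$.

The pieces, with their tails attached, are $\eps$-arcs whose levels are not smaller than that of $\alpha$, and their sum is homologous to $\alpha$, up to the tails at the two endpoints of $\alpha$. These two tails lie in $\col$, hence are good. The pieces of the first two kinds give $\eps$-arcs in $\{h>t\}$ or in $\col$, which are good as well.

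\step{4: The pieces of the third kind.} Such a piece gives an $\eps$-arc made of a path $\sigma\subset D_z$ from $\widehat y_1$ to $\widehat y_2$, together with the second parts of two tails. Each $\widehat y_i$ either lies in $\{h>t\}$, or is the centre $c$ of $D_z$ and belongs to $P\cap\partial M'$. Since $D_z$ is a disc, we may replace $\sigma$ by any path in $D_z$ with the same ends.

Suppose first that $\widehat y_i=c$ and $dh(c)=0$. As $\col$ is bounded by a smooth curve through $c$, one of the two opposite sectors forming $\{z_1^2>z_2^2\}$ contains a direction pointing into $\col$. So a short segment in $\col$ joins $c$ to $\{h>t\}$. Splitting off this segment, we may assume $\widehat y_i\in\{h>t\}$.

Four cases remain.
\begin{itemize}
\item If $\widehat y_1=\widehat y_2=c$, we take $\sigma$ constant.
\item If $\widehat y_1$ and $\widehat y_2$ lie in the same component of $D_z\cap\{h>t\}$, we take $\sigma\subset\{h>t\}$.
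\item If exactly one of them equals $c$, then $dh(c)\ne0$, and we can choose $\sigma$ so as to obtain an arc as in Step 1(a).
\item If they lie in different components of $D_z\cap\{h>t\}$, we can choose $\sigma$ so as to obtain an arc as in Step 1(b).
\end{itemize}
In each case we get a good $\eps$-arc of level at least $t$. Thus $\alpha$ is homologous to a sum of good $\eps$-arcs whose levels are not smaller than its own. Hence $\alpha$ is good, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:sub}]
Fix $R,\eps>0$ and set $\tau:=2\eps R$. Let $U_r^\eps(v)$ be the supremum of the $\tau$-values at $v$ of all $\eps$-systems of order at most $r$. This is a Lipschitz function. Every $0$-system is an $\eps$-system. Conversely, joining each endpoint to its projection turns an $\eps$-system of order $s$ into a $0$-system, and lowers the value by at most $2s\eps|v|$. Therefore
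\[
U_r-r\tau\le U_r^\eps\le U_r\qquad\text{in }B_R:=\{|v|<R\},
\]
and it is enough to show that $U_r^\eps$ is subharmonic in $B_R$.

Let $v_0\in B_R$ lie outside the sets $E$ associated with the surfaces of $\fam$. Given an $\eps$-system, we apply Lemmas \ref{lem:decomp} and \ref{lem:exchange} to each of its arcs in turn. Without decreasing the $\tau$-value at $v_0$, we reach a system in which every $\alpha_i$ is elementary at $v_0$, every $\beta_i$ is elementary at $-v_0$, and all the levels belong to a fixed finite set. In particular the supremum $U_r^\eps(v_0)$ is attained by such a system.

Let $\lambda_i$ and $\lambda'_i$ be the harmonic functions associated with its arcs $\alpha_i$ and $\beta_i$. Homotopies with fixed endpoints do not change the matrix of a system. Hence
\[
U_r^\eps(v)\ge\sum_{i=1}^s\big(\lambda_i(v)+\lambda'_i(-v)-\tau\big)
\]
for $v$ near $v_0$, with equality at $v_0$. The conclusion follows from \ref{S1}.
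\end{proof}

\section{Minimal surfaces with vanishing gap}\label{sec:rigidity}

We now show that $U_1$ detects both topology and non-uniqueness.

\begin{theorem}[\textbf{Rigidity}]\label{teo:rigidity}
If $U_1\equiv0$, then $\fam$ consists of a single surface, which is a disc.
\end{theorem}

The theorem is the combination of the next two lemmas.

\begin{lemma}\label{lem:disc}
If $U_1\equiv0$, then every $M\in\fam$ is a disc.
\end{lemma}

\begin{proof}
The group $H:=H_1(M,\Gamma;\Z_2)$ is the first homology group of the closed surface obtained by attaching an abstract disc to $M$. It therefore carries a nondegenerate intersection form $A\cdot B$. Suppose that $M$ is not a disc, so that $H\ne0$. Every class in $H$ is represented by an arc in $M$, and we set
\[
a(A,v):=\sup_{[\alpha]=A}\ \min_\alpha h_v,\qquad
W(v,w):=\max_{A\cdot B=1}\big(a(A,v)+a(B,w)\big).
\]
The finitely many functions $a(A,\cdot)$ are Lipschitz and positively $1$-homogeneous.

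\step{1: For every $e\in\R^N$ the function $v\mapsto W(v+e,-v)$ is subharmonic.}
An $\eps$-arc in $M$ defines a class in $H_1(M,\col;\Z_2)\cong H$. Let $W^\eps(v,w)$ be the supremum of $\min_\alpha h_v+\min_\beta h_w$ over all $\eps$-arcs in $M$ with $[\alpha]\cdot[\beta]=1$. Then $W^\eps\to W$ locally uniformly as $\eps\to0$.

Suppose that $v_0+e\notin E$ and $-v_0\notin E$. Paths in $\col$ represent the zero class. So, by Lemma \ref{lem:decomp} and bilinearity, $W^\eps(v_0+e,-v_0)$ is attained by two arcs which are elementary at $v_0+e$ and $-v_0$ respectively. As before, $W^\eps(v+e,-v)$ is touched from below at $v_0$ by a harmonic function, and \ref{S1} applies.

\step{2: $W(v,-v)=0$ for all $v$.}
If $W(v,-v)>0$, there are arcs $\alpha,\beta$ in $M$ with $[\alpha]\cdot[\beta]=1$ and $\min_\alpha h_v>\max_\beta h_v$. They are disjoint, so the chords which close them up in the attached disc must cross. Thus $\pair\alpha\beta=1$ and $U_1(v)>0$, against our assumption. Hence the subharmonic function $W(v,-v)$ is nonpositive. It vanishes at the origin, so it vanishes identically.

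\step{3: Conclusion.}
Fix $e\in\R^N$ such that $h_e|_\Gamma$ is a Morse function. By Steps 1 and 2 the functions $g_t(v):=t^{-1}W(v+te,-v)$, $t>0$, are subharmonic and uniformly bounded. At every $v$ where all the functions $a(A,\cdot)$ are differentiable, $g_t(v)$ converges as $t\to0$ to
\[
g(v):=\max\big\{e\cdot\nabla a(A,v)\colon A\cdot B=1,\ a(A,v)+a(B,-v)=0\big\}.
\]
Thus $g$ is bounded and $0$-homogeneous, and $\Delta g\ge0$ in the sense of distributions. It is then a subharmonic function on the closed manifold $\Sph$, so it equals a constant $c_0$ almost everywhere.

On the other hand $a(A,v)\in h_v({\rm Crit}(M,v))$. Indeed, otherwise the flow of a vector field tangent to $\Gamma$ would push an almost optimal arc above the level $a(A,v)$. By Remark \ref{rem:gradient}, for a.e. $v$ the set ${\rm Crit}(M,v)$ contains a point of
\[
Z:=M\cap\{h_e=c_0\}.
\]
But $Z\cap\Gamma$ is finite, so the vectors normal to $\Gamma$ at a point of $Z$ form a null set. Moreover $Z$ has zero area, since $h_e$ is a nonconstant harmonic function on $M$. The vectors normal to $M$ at a point of $Z$ thus form a smooth image of a null subset of the $N$-dimensional normal bundle, which is again a null set. This is a contradiction.
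\end{proof}

\begin{lemma}\label{lem:unique}
If $U_1\equiv0$, then any two surfaces $M_1,M_2\in\fam$ coincide.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:disc} both surfaces are embedded discs. If $\Gamma$ is planar, both coincide with the plane region enclosed by $\Gamma$. Otherwise, by analyticity, the interior points of $M_1$ with nonzero second fundamental form are dense. Let $x_0$ be such a point. By the symmetric role of the two surfaces, it suffices to prove that $x_0\in M_2$.

Choose $v_0$ such that $x_0$ is a nondegenerate critical point of $h_{v_0}|_{M_1}$, and let $x(v)$, $\lambda(v)$ be as in Lemma \ref{lem:harmonic}. We claim that
\begin{equation}\label{eq:claim}
\lambda(v)\in h_v({\rm Crit}(M_2,v))\qquad\text{for all $v$ near $v_0$}.
\end{equation}
Put $t:=\lambda(v)$. By the maximum principle there are arcs $\alpha,\beta$ in $M_1$ which cross once, transversally, at the saddle $x(v)$, and otherwise lie in $\{h_v>t\}$ and $\{h_v<t\}$ respectively. As $M_1$ is a disc, $\pair\alpha\beta=1$.

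Suppose that \eqref{eq:claim} fails. Then $M_2\cap\{h_v=t\}$ is a finite union of disjoint simple arcs transversal to $\Gamma$. If one of them separates the endpoints of $\beta$ in $M_2$, we push it slightly upwards, and obtain an arc $\alpha'\subset\{h_v>t\}$ with $\pair{\alpha'}\beta=1$. If none of them does, the endpoints of $\beta$ lie in the same component of $M_2\cap\{h_v<t\}$. Joining them there, we obtain an arc $\beta'\subset\{h_v<t\}$ with $\pair\alpha{\beta'}=1$. In both cases $U_1(v)>0$, a contradiction.

By \eqref{eq:claim} and Remark \ref{rem:gradient}, $x(v)=\nabla\lambda(v)\in M_2$ for a.e. $v$ near $v_0$. Letting $v\to v_0$ we get $x_0\in M_2$.
\end{proof}

\section{Uniqueness of the solution}\label{sec:uniqueness}

A minimal disc spanning $\Gamma$ exists by the theorem of Douglas and Rad\'o. In view of Theorem \ref{teo:rigidity}, it remains to show that any two minimal surfaces spanning $\Gamma$ belong to a finite family $\fam$ with $U_1\equiv0$.

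\subsection{Proof of Theorem \ref{teo:main}}

Let $\rho$ be the reflection in the statement. After a translation $\rho$ is linear, and there is $e\in\Sph$ such that $\rho v=-v$ for all $v\perp e$. The symmetry enters only through the following lemma.

\begin{lemma}[\textbf{Gaps come in pairs}]\label{lem:pairs}
If $\fam$ is invariant under $\rho$, then $U_2(v)=2U_1(v)$ for all $v\perp e$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic} we only need to prove that $U_2(v)\ge2U_1(v)$. Let $(\alpha,\beta)$ be a $0$-system of order one with positive value at $v$. Since $\rho$ has no fixed point on $\Gamma$, we can move the four endpoints slightly so that, together with their images under $\rho$, they form eight distinct points. Set
\[
\alpha_1:=\alpha,\qquad\beta_1:=\beta,\qquad\alpha_2:=\rho\beta,\qquad\beta_2:=\rho\alpha .
\]
By \ref{L1} we have $\pair{\alpha_1}{\beta_1}=\pair{\alpha_2}{\beta_2}=1$. An involution of a circle without fixed points is conjugate to the antipodal map, and two points of a round circle never alternate with their antipodes. Hence $\pair{\alpha_1}{\beta_2}=0$, and the four arcs form a system of order two. Since $h_v\circ\rho=-h_v$, its value is twice that of $(\alpha,\beta)$.
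\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Let $M_1$ and $M_2$ span $\Gamma$, and take $\fam:=\{M_1,M_2,\rho M_1,\rho M_2\}$. On $\Sph$ put
\[
u_1:=U_1,\qquad u_2:=U_2-U_1 .
\]
By Lemma \ref{lem:basic} these functions are even, and $0\le u_2\le u_1$. Theorem \ref{teo:sub} and \ref{S2} give
\begin{equation}\label{eq:energy}
Q(u_1)+Q(u_2)=Q(U_1,u_1-u_2)+Q(U_2,u_2)\le0 .
\end{equation}
By Lemma \ref{lem:pairs}, $u_1=u_2$ on the equator $\{v\cdot e=0\}$. Therefore
\[
\psi(v):=\begin{cases}u_1(v)&\text{if }v\cdot e\ge0,\\ u_2(v)&\text{if }v\cdot e\le0,\end{cases}
\]
is a Lipschitz function on $\Sph$. Using that $u_1$ and $u_2$ are even, we deduce from \eqref{eq:energy} and \eqref{eq:count} that
\[
Q(\psi)=\tfrac12\big(Q(u_1)+Q(u_2)\big)\le0,
\]
and
\[
\mu(\{\psi\ne0\})=\tfrac12\big(\mu(\{u_1>0\})+\mu(\{u_2>0\})\big)\le\frac12\Big(\frac{\tc(\Gamma)}{2\pi}-1\Big)<\frac12 .
\]
By \ref{S3}, $\psi\equiv0$. Hence $U_1$ vanishes on a hemisphere and, being even, everywhere. Theorem \ref{teo:rigidity} shows that $M_1=M_2$ is a disc, and it is embedded by Theorem \ref{teo:EWW}.
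\end{proof}

\subsection{Proof of Theorem \ref{teo:general}}

\begin{proof}
Let $M_1$ and $M_2$ span $\Gamma$, take $\fam:=\{M_1,M_2\}$, and suppose that $U_1\not\equiv0$. Put $\theta:=\mu(\{U_1>0\})$. By Theorem \ref{teo:sub}, \ref{S2}, \ref{S4} and the Cauchy--Schwarz inequality,
\[
(N-1)\int_{\Sph}U_1^2\,d\mu\ge\int_{\Sph}|\nabla U_1|^2\,d\mu\ge2N(1-\theta)\int_{\Sph}U_1^2\,d\mu ,
\]
where the gradient is taken on the sphere. Thus $\theta\ge\frac{N+1}{2N}$, and \eqref{eq:count} yields $\tc(\Gamma)\ge2\pi(1+\theta)\ge(3+\frac1N)\pi$, a contradiction. So $U_1\equiv0$, and we conclude by Theorems \ref{teo:rigidity} and \ref{teo:EWW}.
\end{proof}

\subsection{The examples of Scherk's surface and of the M\"obius strip}\label{sec:examples}

We first check that $4\pi$ is optimal in Theorem \ref{teo:main}. Scherk's surface
\[
S:=\{x\in\R^3\colon e^{x_3}\cos x_1=\cos x_2\}
\]
is invariant under the half-turn about the $x_3$-axis. It contains the graph $G$ over the square $(-\frac\pi2,\frac\pi2)^2$, and the four vertical lines through the vertices of this square. The Gauss map sends $G$ diffeomorphically onto an open hemisphere, and is a local diffeomorphism along these lines.

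Enlarge $G$ inside $S$ by pushing outwards, smoothly and symmetrically, a bounded portion of two opposite lines. If the perturbation is small, it adds as little total curvature as we wish. The Gauss image of the new domain $G'$ strictly contains a hemisphere, so its first Dirichlet eigenvalue is less than $2$. By Schwarz's criterion (see \cite{BdC}), the disc $G'\cap\{|x_3|<L\}$ is unstable for all large $L$.

The boundary of this disc has eight right angles, and its four horizontal sides converge in $C^2$, up to translation, to segments as $L\to\infty$. Rounding the corners symmetrically, we obtain smooth curves with the symmetry of Theorem \ref{teo:main} and total curvature arbitrarily close to $4\pi$. Each of them bounds an unstable minimal disc, besides the Douglas--Rad\'o solution.

Next we check that reflections through planes cannot be allowed in $\R^4=\mathbb C^2$. The conformal harmonic map
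\[
(t,\vartheta)\mapsto\big(2\sinh t\;e^{i\vartheta},\ \cosh2t\;e^{2i\vartheta}\big),\qquad|t|\le T,
\]
parametrizes a minimal M\"obius strip, well known from \cite{FS}. Its boundary is invariant under the reflection $(w_1,w_2)\mapsto(-w_1,w_2)$, does not meet the fixed plane, and has total curvature
\[
2\pi\Big(\frac{\sinh^2T+4\cosh^22T}{\sinh^2T+\cosh^22T}\Big)^{1/2}<4\pi .
\]

\section{Comparison with the Plateau problem with partial free boundary}\label{sec:free}

Let $\gamma\subset\R^2\times[0,+\infty)$ be a simple arc which meets the plane $\{x_3=0\}$ exactly at its endpoints $p$ and $q$. We assume that the union $\Gamma$ of $\gamma$ and of its mirror image in this plane is a smooth curve.

By a \emph{solution of the partially free problem} we mean a continuous map of a compact connected surface into $\R^3$ with the following properties. It is conformal and harmonic in the interior, and it sends one boundary arc homeomorphically onto $\gamma$. On the rest of the boundary, called the free boundary, it is of class $C^1$, takes values in $\{x_3=0\}$, and meets this plane orthogonally. The surface may have any topological type, and the free boundary may contain closed curves.

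\begin{theorem}[\textbf{Uniqueness with partial free boundary}]\label{teo:free}
Suppose that $\gamma$ has total curvature less than $2\pi$. Suppose also that $\gamma$ is invariant under a reflection in a vertical plane, or under a half-turn about a vertical line, which exchanges $p$ and $q$. Then the partially free problem has exactly one solution. It is an embedded disc, and its free boundary is a simple arc from $p$ to $q$.
\end{theorem}

\begin{proof}
We have $\tc(\Gamma)<4\pi$. Composing the symmetry of $\gamma$ with the reflection in $\{x_3=0\}$, we get a reflection through a line or a point of $\{x_3=0\}$ which preserves $\Gamma$. It exchanges $p$ and $q$, the only points of $\Gamma$ in this plane, so it fixes no point of $\Gamma$. By Theorem \ref{teo:main}, $\Gamma$ bounds a unique minimal surface $D$, which is an embedded disc.

By uniqueness, the reflection in $\{x_3=0\}$ maps $D$ to itself. It acts on $D$ as an isometric involution which reverses the orientation of $\Gamma$. Its fixed set in $D$ is therefore a simple arc $\sigma$ from $p$ to $q$, along which $D$ is orthogonal to the plane. The half $D^+$ of $D$ bounded by $\gamma\cup\sigma$ is a solution.

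Conversely, by Schwarz reflection across the free boundary, the double of any solution is a minimal surface spanning $\Gamma$. It is thus an embedding onto $D$, and the solution is $D^+$.
\end{proof}

When $\gamma$ is also Cartesian over the boundary of a convex domain, \cite[Theorem 6.1]{BMS} identifies $D^+$ with the graph of a non-parametric minimizer. In that case $\Gamma$ lies on a convex cylinder, and uniqueness can also be deduced from \cite{Me,MY}. Theorem \ref{teo:free} shows that, for a symmetric arc, neither convexity nor the Cartesian structure is needed for uniqueness.

\end{document}
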